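\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vu}{\mathbf u}
\newcommand{\vh}{\mathbf h}
\newcommand{\vz}{\mathbf z}
\newcommand{\vv}{\mathbf v}
\newcommand{\vN}{\mathbf N}
\newcommand{\vn}{\mathbf n}
\newcommand{\vA}{\mathbf A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sN}{\mathsf N}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\bP}{\mathbb P}
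\newcommand{\bT}{\mathbb T}
\newcommand{\bR}{\mathbb R}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Sharp well-posedness in MHD with surface tension]{Sharp well-posedness of the free boundary problem in incompressible MHD with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two phase problem for ideal incompressible magnetohydrodynamics with surface tension is well-posed in $H^s$, in the sense of Hadamard, for every real $s>5/2$. The densities and the shape of the interface are arbitrary. Norm inflation occurs at $s=5/2$. The lifespan is at least of the order of the surface tension coefficient, and this order is optimal in general. Under the Syrovatskij condition the lifespan is uniform, and the zero surface tension limit holds strongly in the norm of the data, with an explicit rate in a weaker norm.
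\end{abstract}
\maketitle

\section{Introduction}
\subsection{Presentation of the problem}
Let $\Om$ be a bounded smooth domain in $\bR^3$, or the slab $\bT^2\times(-1,1)$. A moving closed surface divides $\Om$ into two regions filled with conducting fluids of constant densities $\rho^\pm>0$. In each region the velocity, the magnetic field and the total pressure satisfy
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\rho^\pm(\pa_t\vu^\pm+\vu^\pm\cdot\na\vu^\pm)-\vh^\pm\cdot\na\vh^\pm+\na p^\pm=0,\\
&\pa_t\vh^\pm+\vu^\pm\cdot\na\vh^\pm-\vh^\pm\cdot\na\vu^\pm=0,\\
&\dv\vu^\pm=\dv\vh^\pm=0.
\end{aligned}\right.
\end{equation}

To describe the interface, fix a smooth closed surface $S$ dividing $\Om$ into two connected sets $\Om_*^\pm$. Fix also smooth coordinates $(y,r)\in S\times[-1,1]$ on a collar of $S$, with $\pm r>0$ in $\Om_*^\pm$. After reparametrizing $r$ along each fibre, and moving $S$ accordingly, we may assume that the volume element is $dy\,dr$ for a smooth density $dy$ on $S$. For $|f|<1$ put
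\[
\Gamma_f=\{r=f(y)\},\qquad \vN_f=\na(r-f(y)),\qquad H(f)=-\dv(\vN_f/|\vN_f|)\big|_{\Gamma_f},
\]
and let $\Om_f^\pm$ be the two sides of $\Gamma_f$. This is no restriction on the shape: a closed $C^1$ surface is such a graph in the collar generated by a smooth transversal vector field. In the slab one may take $(y,r)=(x',x_3)$.

With $\si\ge0$ the surface tension coefficient and $\vn$ the outer normal of $\pa\Om$, the boundary conditions are
\begin{equation}\label{bc}
\left\{\begin{aligned}
&p^+-p^-=\si H(f),\quad \vu^\pm\cdot\vN_f=\pa_tf,\quad \vh^\pm\cdot\vN_f=0&&\text{on }\Gamma_f,\\
&\vu^\pm\cdot\vn=\vh^\pm\cdot\vn=0&&\text{on }\pa\Om.
\end{aligned}\right.
\end{equation}
Initial data $(f_0,\vu_0^\pm,\vh_0^\pm)$ are always assumed compatible. That is, the fields are divergence free and tangent to $\pa\Om$, and $\vu_0^+\cdot\vN_{f_0}=\vu_0^-\cdot\vN_{f_0}$, $\vh_0^\pm\cdot\vN_{f_0}=0$ on $\Gamma_{f_0}$. Rescaling time, we assume $\si\le1$.

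We also allow $\rho^+=0$, which is the one phase problem. In that case all quantities with index $+$ are omitted, and $\Om_*^+$ need not be connected.

\subsection{Background and related works}
A vortex sheet is subject to the Kelvin--Helmholtz instability, which can be suppressed by surface tension or by a magnetic field. For the first mechanism, see Ambrose--Masmoudi \cite{AM}, Cheng--Coutand--Shkoller \cite{CCS} and Shatah--Zeng \cite{SZ}. The second goes back to Syrovatskij \cite{Syr}. Nonlinear a priori estimates were obtained by Coulombel--Morando--Secchi--Trebeschi \cite{CMST}. Sun--Wang--Zhang \cite{SWZ} proved existence and uniqueness for $\si=0$ under the Syrovatskij condition, for graphs in the slab and integers $s\ge3$.

For $\si>0$, Li--Li \cite{LL} proved existence and uniqueness for graphs in the slab, $\rho^\pm=1$ and integers $s\ge6$, and justified the limit $\si\to0$ by weak compactness. Liu--Xin \cite{LX1} removed the graph assumption. For simply connected phases they obtain existence in $H^{3k/2}$ for integers $k\ge2$, and uniqueness and continuous dependence for $k\ge3$, hence from $H^{9/2}$ on. In the slab they also prove weak convergence along a subsequence as $\si\to0$, for $k\ge3$. Compressible sheets and their limits are studied by Zhang \cite{Zh}.

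For the one phase problem without surface tension, under the Taylor sign condition, the range $s>5/2$ was reached by Ifrim--Pineau--Tataru--Taylor \cite{IPTT}; see also Hao--Yang \cite{HY}. With surface tension, well-posedness is known in $H^{9/2}$ \cite{GLZ,LX2}. Luo--Yang \cite{LY} recently proved $H^3$ a priori estimates in general domains, and they list $H^3$ well-posedness as an open problem. In the other direction, Bourgain--Li \cite{BL} showed that the Euler equations are ill-posed in $H^{5/2}(\bR^3)$, and Wan--Ye--Yin \cite{WYY} proved ill-posedness in supercritical spaces for MHD without an interface.

\subsection{Main results}
We measure the size of a state by
\[
E_s=\|f\|_{H^{s+1/2}(S)}+\si^{1/2}\|f\|_{H^{s+1}(S)}+\sum_\pm\|(\vu^\pm,\vh^\pm)\|_{H^s(\Om_f^\pm)},
\]
where the second term is absent if $\si=0$. A solution is \emph{of class $H^s$} on $[0,T]$ if $E_s$ and $\|p^\pm\|_{H^2}$ are bounded and $\sup|f|<1$. Fields on different domains are compared after composition with the diffeomorphism $\Psi_f:\Om_*^\pm\to\Om_f^\pm$ of Section 2.

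Let $\vv^\top$ denote the $y$-component of a vector $\vv$ on $\Gamma_f$. Put $\bar\rho=\rho^++\rho^-$ and $[\vu]=\vu^+-\vu^-$. Fix a metric on $S$, and for $\xi\in T^*S$ set
\begin{equation}\label{b}
b(y,\xi)=\frac1{\bar\rho}\sum_\pm(\vh^{\pm\top}\cdot\xi)^2-\frac{\rho^+\rho^-}{\bar\rho^2}([\vu]^\top\cdot\xi)^2,\qquad \Lambda=\min_{|\xi|=1}b.
\end{equation}
The Syrovatskij condition is $\Lambda>0$. All constants may depend on $\Om$, the collar and $\rho^\pm$.

\begin{theorem}\label{thm1}
Let $5/2<s_0\le s$, $\si\in[0,1]$ and $c_0\in(0,1/2)$. Suppose that the data satisfy $E_s<\infty$, $E_{s_0}\le M_0$ and $|f_0|\le1-2c_0$. Assume one of the following:
\begin{itemize}
\item[(A)] $\si>0$, in which case we put $\tau=\si$;
\item[(B)] $\Lambda\ge2c_0$ initially, in which case we put $\tau=1$.
\end{itemize}
Then there is $c=c(s,s_0,c_0,M_0)>0$ such that \eqref{mhd}--\eqref{bc} has a unique solution of class $H^s$ on $[0,T]$, $T=c\tau$. Moreover:
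\begin{itemize}
\item[1.] $(f,\si^{1/2}f,\vu,\vh)\in C([0,T];H^{s+1/2}\times H^{s+1}\times H^s\times H^s)$;
\item[2.] $|f|\le1-c_0$ and $E_{s_0}\le C(s,s_0,c_0,M_0)$, and $\Lambda\ge c_0$ in case \textup{(B)};
\item[3.] the solution depends continuously on the data in the topology of item 1.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm2}
In case \textup{(B)} the following hold.
\begin{itemize}
\item[1.] The solution is jointly continuous in $\si\in[0,1]$ and the data. Precisely, if $\si_n\to\si$ and $(f^n,\si_n^{1/2}f^n,\vu^n,\vh^n)$ converges to $(f,\si^{1/2}f,\vu,\vh)$ in $H^{s+1/2}\times H^{s+1}\times H^s\times H^s$ at $t=0$, then it does so uniformly on $[0,T]$.
\item[2.] For fixed data with $f_0\in H^{s+1}$, there are $T,C>0$ independent of $\si$ such that
\[
\sup_{[0,T]}\Big(\|f^\si-f^0\|_{H^{3/2}}+\|(\vu^\si-\vu^0,\vh^\si-\vh^0)\|_{H^1}\Big)\le C\si^{\min\{1,\frac{s-1}2\}}.
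\]
The left side is not $o(\si)$ unless $H(f_0)$ is constant.
\end{itemize}
\end{theorem}

Neither the range of $s$ nor the order of $T$ in case (A) can be improved.

\begin{theorem}\label{thm3}
Let $\Om$ be the slab and $(y,r)=(x',x_3)$.
\begin{itemize}
\item[1.] Let $\rho^\pm=1$, $\si\in[0,1]$ and $3/2<s\le5/2$. For every $\ep>0$ there is a smooth solution on $[0,\ep]$ with $E_s(0)\le\ep$ and $E_s(\ep)\ge1/\ep$.
\item[2.] Let $s>5/2$, and consider a planar sheet with constant horizontal fields and $\Lambda<0$. Given $\ep,A>0$, there is $L$ such that, for all small $\si>0$, some smooth data with $f_0=0$, whose fields are within $\ep$ of those of the planar sheet in $H^s$, admit no solution of class $H^s$ on $[0,L\si]$ with $\sup E_s\le A$.
\end{itemize}
\end{theorem}

\begin{remark}
With $\rho^+=0$ and $s=3$, Theorem \ref{thm1} answers the question raised in \cite{LY}. With $\vh=0$ it applies to rotational capillary drops and vortex sheets. Since $T$ does not depend on $E_s$, a solution can be continued in $H^s$ as long as $E_{s_0}$ and $(1-\sup|f|)^{-1}$ stay bounded and, if $\si=0$, $\Lambda$ stays away from zero.

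We do not decide whether the lifespan is uniform in $\si$ when $\Lambda=0$. The examples in Theorem \ref{thm3}(1) do not satisfy the Syrovatskij condition.
\end{remark}

The equation for the interface is derived as in \cite{SWZ,LL}. Its paralinearization and symmetrization follow Alazard--M\'etivier \cite{AlM} and Alazard--Burq--Zuily \cite{ABZ1,ABZ2}. To reach $s>5/2$ uniformly in $\si$, we work in a symbolic calculus on $S$ in which each remainder contains at most one factor of size $\si^{-1/2}$. In the interior we evolve one-forms modulo gradients, in the spirit of \cite{AK}, so that no topological assumption is needed. All estimates are made in Sobolev spaces with an arbitrary frequency weight, which yields higher regularity and continuous dependence at the same time. Such weights were used by Koch--Tzvetkov \cite{KT}, and they are a form of the frequency envelope method \cite{ABITZ}. Theorem \ref{thm3}(1) uses the large deformation mechanism of \cite{BL}.

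Section 2 sets up the spaces and the elliptic theory, and Section 3 reformulates the problem. Section 4 contains the linear estimates, and Section 5 proves existence and stability. Theorems \ref{thm1} and \ref{thm2} are proved in Section 6, and Theorem \ref{thm3} in Section 7. The paradifferential tools are collected in the Appendix.

\section{Weighted spaces, reference domain and Neumann--Dirichlet operator}
\subsection{Weighted spaces}
Fix $s_0>5/2$ and $K\ge0$. A \emph{weight} is a sequence with $\varpi_0=1$ and $\varpi_j\le\varpi_{j+1}\le2^K\varpi_j$. With the Littlewood--Paley blocks $\Delta_j$, put
\[
\|u\|_a^2=\sum_{j\ge0}4^{ja}\varpi_j^2\|\Delta_ju\|_{L^2}^2.
\]
This norm is defined on $\Om_*^\pm$ by restriction. On closed surfaces it is defined by charts and written $|u|_a$. The symbol $H^a$ always refers to $\varpi\equiv1$. We also put
\[
|u|_{a,\si}=|u|_a+\si^{1/2}|u|_{a+1/2},\qquad
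|u|^*_{a,\si}=\inf\{|u_1|_a+|u_2|_{a-1/2}:u=u_1+\si^{1/2}u_2\}.
\]
\emph{Constants never depend on $\si$, and depend on $\varpi$ only through $K$.} For $a'<a$ and any $\mu$, splitting frequencies gives
\begin{equation}\label{interp}
\|u\|_{a'}\le\ep\|u\|_a+C_\ep\|u\|_{H^\mu}.
\end{equation}

\begin{lemma}\label{transfer}
Let $\eta>0$. If a linear operator $L$ is bounded from $H^\mu$ to $H^{\mu-k}$ for $\mu=a-\eta$ and $\mu=a+K+\eta$, then $\|Lu\|_{a-k}\le C\|u\|_a$.
\end{lemma}
\begin{proof}
Use the first bound for $j\le i$ and the second for $j>i$. This gives
\[
2^{j(a-k)}\varpi_j\|\Delta_jL\Delta_iu\|_{L^2}\le C2^{-\eta|i-j|}2^{ia}\varpi_i\|\Delta_iu\|_{L^2},
\]
and Schur's test concludes.
\end{proof}
The same proof applies on domains and surfaces, to the norms $|\cdot|_{a,\si}$, and to spaces that are $L^2$ in an extra variable. Hence traces, extensions and paradifferential operators obey their usual bounds in the weighted norms. The same is true of products and compositions, see \eqref{prod}--\eqref{bony}.

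\subsection{Reference domain}
Let $|f|\le1-c_0$. Choose $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$, $0\le\chi\le1$ and $(1-c_0)|\chi'|\le1-c_0/2$. Put
\[
\tilde f(y,r)=\chi(r)e^{\delta^2r^2\Delta_S}f,\qquad \Psi_f(y,r)=(y,r+\tilde f(y,r)),
\]
and let $\Psi_f$ be the identity outside the collar. By the maximum principle and the spectral theorem,
\[
|\pa_r\tilde f|\le1-c_0/2+C\delta\|f\|_{H^{5/2}},\qquad \|\tilde f\|_{a+1/2}\le C_\delta|f|_a\quad(a\ge0).
\]
We fix $\delta$ so that $1+\pa_r\tilde f\ge c_0/4$ whenever $\|f\|_{H^{5/2}}\le M_0+2$, and we consider only such $f$. Then $\Psi=\Psi_f$ is a diffeomorphism taking $\Om_*^\pm$ to $\Om_f^\pm$. If $f\in H^{s+1/2}$, it is of class $H^{s+1}$, so composition with it preserves $H^s$ \cite{IKT}.

Put $J=\det\na\Psi$ and $\vA=J(\na\Psi)^{-1}(\na\Psi)^{-T}$. The Laplacian becomes $J^{-1}\dv(\vA\na\cdot)$. In Sections 2--4 we assume $|f|_{s_0+1/2,\si}\le A$, and $C$ may depend on $A$. Then $\vA$ is uniformly positive definite, and by \eqref{moser}
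\begin{equation}\label{A}
\|\vA\|_{s_0}+\si^{1/2}\|\vA\|_{s_0+1/2}\le C.
\end{equation}
Let $\vn_*=\mp\na r$ on $S$ and $\vn_*=\vn$ on $\pa\Om$. Fluxes through $S$ are densities with respect to $dy$.

\begin{lemma}\label{neumann}
Let $1\le a\le s_0$, and let $v\in H^1$ solve
\[
\dv(\vA\na v+F)=k\ \text{ in }\Om_*^\pm,\qquad \vn_*\cdot(\vA\na v+F)=\phi\ \text{ on }\pa\Om_*^\pm.
\]
Then $\|\na v\|_a\le C(\|F\|_a+\|k\|_{a-1}+|\phi|_{a-1/2})$. If $\varpi\equiv1$ and $k=0$, this also holds for $0\le a\le1$.
\end{lemma}
\begin{proof}
The variational estimate bounds $\na v$ in $L^2$. It gives the case $a=0$, and $0<a<1$ follows from $a=0,1$ by interpolation. Let $a\ge1$. By approximation we may assume that $\vA$ and the data are smooth. Normalize $v$ to have mean zero.

Let $\chi_1$ be a cutoff to a ball of radius $\ep$. Straighten the boundary if the ball meets it, and let $\vA_0$ be the value of $\vA$ at the centre. Then $v_1=\chi_1v$ solves a Neumann problem for $\dv(\vA_0\na\cdot)-1$, with $F$ replaced by
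\[
(\vA-\vA_0)\na v_1+\chi_1F-v\vA\na\chi_1
\]
and $k$ by $\chi_1k+\na\chi_1\cdot(\vA\na v+F)-v_1$. The solution operator of this constant coefficient problem is bounded from $H^\mu\times H^{\mu-1}\times H^{\mu-1/2}$ to $H^{\mu+1}$ for all $\mu>1/2$. Hence Lemma \ref{transfer} applies to it.

Since $\vA$ is Lipschitz, \eqref{prod} with $(a_1,a_2)=(s_0,a-1)$ gives
\[
\|(\vA-\vA_0)\na v_1\|_a\le C\ep\|\na v_1\|_a+C_\ep\|\na v_1\|_{a-1}.
\]
Absorb the first term and sum over a partition of unity. This bounds $\|v\|_{a+1}$ by the data and $C\|v\|_a$, and \eqref{interp} concludes.
\end{proof}

\subsection{The Neumann--Dirichlet operator}
Let $\Pi$ be the orthogonal projection of $L^2(S,dy)$ onto functions of mean zero. Define $G^\pm\phi=\Pi(v|_S)$, where $\dv(\vA\na v)=0$ in $\Om_*^\pm$, with outward flux $\Pi\phi$ on $S$ and zero flux on $\pa\Om$. The operator $G^\pm$ is symmetric, and
\[
\langle G^\pm\phi,\phi\rangle=\int\vA\na v\cdot\na v\ge c\|\Pi\phi\|_{H^{-1/2}}^2.
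\]
We may therefore define a bounded symmetric operator $H^{1/2}\to H^{-1/2}$ by
\[
\cM=(\rho^+G^++\rho^-G^-)^{-1}\Pi .
\]

\section{Reformulation of the problem}
\subsection{The unknowns}
In each phase introduce the Els\"asser fields $\vz=\vu+\vh/\sqrt\rho$ and $\vz'=\vu-\vh/\sqrt\rho$. We omit the index $\pm$, and every statement about $\vz$ has a counterpart with $\vz$ and $\vz'$ exchanged. The evolution equations in \eqref{mhd} become
\begin{equation}\label{els}
\pa_t\vz+\vz'\cdot\na\vz=-\na P,\qquad \pa_t\vz'+\vz\cdot\na\vz'=-\na P,\qquad P=p/\rho.
\end{equation}
We identify vector fields with one-forms. Let $\bP$ be the Leray projector of the fixed domain $\Om_*^\pm$; its kernel consists of the gradients. Put
\[
\theta=\vu^\pm\cdot\vN_f,\qquad\tilde\vz=\vz\circ\Psi,\qquad\zeta=(\na\Psi)^T\tilde\vz,\qquad\alpha=\bP\zeta.
\]
Our unknown is $U=(f,\theta,\alpha)$, where $\alpha$ collects the forms associated with $\vz^\pm$ and $\vz'^\pm$. It ranges over an open subset of the \emph{linear} space defined by $\Pi\theta=\theta$ and $\bP\alpha=\alpha$, with the norm
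\[
\|U\|_{a,\si}=|f|_{a+1/2,\si}+|\theta|_{a-1/2}+\|\alpha\|_a.
\]
For $\varpi\equiv1$ this space is denoted by $X^a_\si$.

Conversely, $U$ determines compatible fields. Indeed $\zeta=\alpha+\na\varphi$, where $\varphi$ is found from the Neumann problem
\begin{equation}\label{recover}
\dv(\vA\zeta)=0,\qquad \vA\zeta\cdot\na r=\theta\ \text{ on }S,\qquad\vA\zeta\cdot\vn=0\ \text{ on }\pa\Om.
\end{equation}
From now on $\|U\|_{s_0,\si}\le A$. We call $t\mapsto U(t)$ an \emph{$(A,A')$-path} if in addition
\begin{equation}\label{path}
|\pa_tf|_{s_0-1/2}+|\pa_t\theta|^*_{s_0-3/2,\si}+\|\pa_t\alpha\|_{s_0-1}\le A'.
\end{equation}

\begin{lemma}\label{fields}
We have $\|\zeta\|_{s_0}+\|\tilde\vz\|_{s_0}\le C$. Along an $(A,A')$-path, $\pa_t\tilde\vz=Z_1+\si^{1/2}Z_2$ with
\[
\|\pa_t\vA\|_{s_0-1}+\|Z_1\|_{s_0-1}+\|Z_2\|_{s_0-3/2}\le C(A,A').
\]
In particular, the trace of $\pa_t\tilde\vz$ is bounded in $L^\infty(S)+\si^{1/2}L^4(S)$.
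\end{lemma}
\begin{proof}
For the first bound, apply Lemma \ref{neumann} to \eqref{recover} with $F=\vA\alpha$. The bound on $\pa_t\vA$ follows from that on $\pa_tf$. The function $\pa_t\varphi$ solves a Neumann problem with $F=\vA\pa_t\alpha+(\pa_t\vA)\zeta$ and flux $\mp\pa_t\theta$. Split $\pa_t\theta$ according to \eqref{path}, and use Lemma \ref{neumann} with $a=s_0-1$ and $a=s_0-3/2$. Finally, $H^{s_0-3/2}(S)\subset L^\infty$ and $H^{s_0-2}(S)\subset L^4$.
\end{proof}

\subsection{Equations in the interior}
Define
\[
V=(\na\Psi)^{-1}\big(\tilde\vz'-\tilde\theta\,(\pa_r)\circ\Psi\big),\qquad Z=\sum_{i=1}^3\tilde z_i\,d\tilde z_i',
\]
where $\tilde\theta$ is the extension of $\theta$ defined like $\tilde f$. The field $V$ is tangent to $\pa\Om_*^\pm$. Since $dZ=\sum d\tilde z_i\wedge d\tilde z_i'$,
\begin{equation}\label{VZ}
\|V\|_{s_0}+\|Z\|_{s_0-1}+\|dZ\|_{s_0-1}\le C.
\end{equation}
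Let $\cL_V$ be the Lie derivative. If $\pa_tf=\theta$, then $\tilde\theta\,(\pa_r)\circ\Psi=\pa_t\Psi$. Since $\cL_{\vz'}\vz=\vz'\cdot\na\vz+\sum z_i\,dz_i'$, we get
\begin{equation}\label{lie}
\Psi^*(\pa_t\vz+\vz'\cdot\na\vz)=\pa_t\zeta+\cL_V\zeta-Z.
\end{equation}
By Cartan's formula, $\bP\cL_V\zeta=\bP\cL_V\alpha=\bP\iota_Vd\alpha$.

\subsection{Evolution of the scaled normal velocity}
Suppose $\pa_tf=\theta$. Differentiate the identity $(\pa_t+\vz\cdot\na)(r-f)=0$ along $\pa_t+\vz'\cdot\na$, which is tangent to the moving interface. This gives
\begin{equation}\label{normal}
\vN_f\cdot(\pa_t\vz+\vz'\cdot\na\vz)=\pa_t\theta+g,
\end{equation}
where
\begin{equation}\label{g}
\begin{aligned}
g&=2\vu^\top\cdot\na\theta-\na^2(r-f)(\vz,\vz')\\
&=2\vu^\top\cdot\na\theta+\na_S^2f(\vz^\top,\vz'^\top)+\mathfrak q(y,f,\na f)(\vz,\vz').
\end{aligned}
\end{equation}
Here $\mathfrak q$ is a symmetric bilinear form depending smoothly on its arguments. In the same way, $\vn\cdot(\pa_t\vz+\vz'\cdot\na\vz)=-\mathrm{II}(\vz,\vz')$ on $\pa\Om$, where $\mathrm{II}$ is the second fundamental form.

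Let $q^\pm$ solve
\begin{equation}\label{q}
\dv(\vA\na q)=-J\tr(\na\vz\na\vz')\circ\Psi,\qquad \vn\cdot\vA\na q=\mathrm{II}(\vz,\vz')\ \text{ on }\pa\Om,
\end{equation}
with the constant flux on $S$ that makes the problem solvable, and with mean zero on $S$. Put $[\rho q]=(\rho^+q^+-\rho^-q^-)|_S$. By Lemma \ref{neumann} and \eqref{prod},
\begin{equation}\label{qg}
|[\rho q]|_{s_0+1/2}+|g^\pm|_{s_0-3/2}\le C.
\end{equation}
The reduced system is
\begin{equation}\label{red}
\left\{\begin{aligned}
&\pa_tf=\theta,\\
&\pa_t\theta=\cF(U):=\cM\Big(\si H(f)-[\rho q]-\sum_\pm\rho^\pm G^\pm g^\pm\Big),\\
&\pa_t\alpha=\bP(Z-\iota_Vd\alpha).
\end{aligned}\right.
\end{equation}
By \eqref{VZ} and Proposition \ref{para} below, a solution of \eqref{red} with $\|U\|_{s_0,\si}\le A$ is an $(A,C)$-path.

\begin{proposition}\label{equiv}
The solutions of \eqref{mhd}--\eqref{bc} of class $H^{s_0}$ correspond exactly to the solutions of \eqref{red} that are bounded in $X^{s_0}_\si$.
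\end{proposition}
\begin{proof}
In both classes $\pa_tf=\theta$, and $\pa_t\tilde\vz$ is bounded in $H^1$. This justifies \eqref{lie} and \eqref{normal}. By \eqref{lie}, the last equation of \eqref{red} says precisely that
\[
\pa_t\vz+\vz'\cdot\na\vz=-\na P,\qquad\pa_t\vz'+\vz\cdot\na\vz'=-\na P'
\]
for some $P,P'\in H^2$. Then $\Delta P=-\tr(\na\vz\na\vz')$, with $\vN_f\cdot\na P=-\pa_t\theta-g$ on $\Gamma_f$ and $\vn\cdot\na P=\mathrm{II}(\vz,\vz')$ on $\pa\Om$. These data are symmetric in $\vz,\vz'$. Hence $\na P'=\na P$, and \eqref{els} holds.

Comparing with \eqref{q}, we find
\[
\Pi(P^\pm\circ\Psi|_S)=q^\pm|_S\pm G^\pm(\pa_t\theta+g^\pm).
\]
So the second equation of \eqref{red} is equivalent to $\Pi(p^+-p^--\si H(f))=0$. The mean is fixed by the additive constant in $p^-$.
\end{proof}

\section{Energy estimates for the linearized system}
We use the quantization $\Op$, the symbol classes $\Sigma^k$ and the remainder classes $\fR^k$ of the Appendix.

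\subsection{Paralinearization of $G^\pm$, $\cM$ and $H$}
\begin{proposition}\label{ND}
There are real symbols $\gamma^\pm\in\Sigma^{-1}$, even in $\xi$ and with the same positive elliptic principal part, such that $R^\pm=G^\pm-\Op(\gamma^\pm)$ satisfies
\begin{align}
|R^\pm\phi|_{a+2}&\le C|\phi|_a&&(1/2\le a\le s_0-3/2),\label{ND1}\\
\si^{1/2}|R^\pm\phi|_{a+5/2}&\le C|\phi|_a&&(1/2\le a\le s_0-2).\label{ND2}
\end{align}
If $\varpi\equiv1$, then \eqref{ND1} holds down to $a=-1/2$, and \eqref{ND2} down to $a=-2$.
\end{proposition}
\begin{proof}
We treat $G^-$; for $G^+$, change $r$ into $-r$. We may assume that $f$ and $\phi$ are smooth and that $\Pi\phi=\phi$. Let first $a\ge-1/2$. Let $v$ be the function defining $G^-\phi$, with mean zero on $S$, and put $Q=\vA\na v\cdot\na r$. Lemma \ref{neumann} gives
\begin{equation}\label{vQ}
\|v\|_{a+3/2}+\|Q\|_{a+1/2}\le C|\phi|_a.
\end{equation}
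For $-1<r<0$ the equation for $v$ is the system
\[
\pa_rv=\fa Q-\fb\cdot\na_yv,\qquad\pa_rQ=-\dv_y(\fb Q+\fc\na_yv).
\]
Here the function $\fa>0$, the vector field $\fb$ and the symmetric tensor $\fc>0$ are smooth functions of $(y,r)$ and $\vA$. Write $[u]_\mu^2=\int_{-1}^0|u(r)|_\mu^2\,dr$. By \eqref{A} and the trace theorem,
\begin{equation}\label{Atr}
[\vA]_{s_0}+\sup_r\Big(|\vA|_{s_0-1/2,\si}+|\na\vA|_{s_0-3/2,\si}+|\na^2\vA|_{s_0-5/2,\si}\Big)\le C.
\end{equation}

\emph{Step 1: paralinearization.} Put $\sV=\Op(i\fb\cdot\xi-\frac12\dv_y\fb)$. We claim that
\[
\pa_rv=\Op(\fa)Q-\sV v+F_1,\qquad\pa_rQ=\sV^*Q+\Op(\fc(\xi,\xi))v+F_2,
\]
where, in the ranges of \eqref{ND1} and \eqref{ND2} respectively,
\begin{equation}\label{F12}
[F_1]_{a+3/2}+[F_2]_{a+1/2}\le C|\phi|_a,\qquad\si^{1/2}\big([F_1]_{a+2}+[F_2]_{a+1}\big)\le C|\phi|_a.
\end{equation}
Expand $\fb$ and $\fc$ in finitely many smooth vector fields, and replace each scalar coefficient $u$ by $\Op(u)$. The errors made in composing these operators with the vector fields are covered by Lemma \ref{calc}(3) and \eqref{vQ}.

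It remains to estimate $(u-\Op(u))X$, where $X$ is $Q$ or a tangential derivative of $v$. By \eqref{mult1}, \eqref{mult2} and \eqref{Atr},
\begin{align*}
[(u-\Op(u))X]_{a+3/2}&\le C[u]_{s_0}\sup_r|X|_a&&(0<a\le s_0-3/2),\\
[(u-\Op(u))X]_{a+3/2}&\le C\sup_r|u|_{s_0-1/2}\,[X]_{a+1/2}&&(-1/2\le a\le0),\\
\si^{1/2}[(u-\Op(u))X]_{a+2}&\le C\si^{1/2}\sup_r|u|_{s_0}\,[X]_{a+1/2}&&(-1/2\le a\le s_0-2).
\end{align*}
Each right side is at most $C|\phi|_a$, which proves \eqref{F12}.

\emph{Step 2: factorization.} Let $\sN=\Op(\lambda^{(1)}+\lambda^{(0)})$, where
\[
\lambda^{(1)}=\sqrt{\fc(\xi,\xi)/\fa},\qquad
\lambda^{(0)}=\frac{\{\lambda^{(1)},\fb\cdot\xi\}-\lambda^{(1)}\dv_y\fb-\pa_r\lambda^{(1)}}{2\fa\lambda^{(1)}}.
\]
These symbols are real and even. By \eqref{Atr}, their sum belongs to $\Sigma^1$. Also $\pa_r\lambda^{(0)}$ and $\si^{1/2}\pa_r\lambda^{(0)}$ are bounded in $\Gamma^0(L^2)$ and $\Gamma^0(L^4)$ respectively, so that $\Op(\pa_r\lambda^{(0)})\in\fR^1$.

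Modulo $\fR^1$, Lemma \ref{calc}(3) shows that $\sN\Op(\fa)\sN$ has symbol $\fa(\lambda^{(1)})^2+2\fa\lambda^{(1)}\lambda^{(0)}$, and that $\sV^*\sN+\sN\sV$ has symbol $\{\lambda^{(1)},\fb\cdot\xi\}-\lambda^{(1)}\dv_y\fb$. Hence
\[
R_0:=\Op(\fc(\xi,\xi))+\sV^*\sN+\sN\sV-\sN\Op(\fa)\sN-\pa_r\sN\in\fR^1.
\]
The function $W=Q-\sN v$ satisfies
\begin{equation}\label{W}
\pa_rW+(\sN\Op(\fa)-\sV^*)W=F:=R_0v+F_2-\sN F_1.
\end{equation}
In the respective ranges, $[F]_{a+1/2}$ and $\si^{1/2}[F]_{a+1}$ are at most $C|\phi|_a$.

\emph{Step 3: parabolic estimate.} The principal symbol in \eqref{W} has real part $\fa\lambda^{(1)}\ge c|\xi|$. By G\aa rding's inequality and Lemma \ref{transfer}, the solution of \eqref{W} vanishing at $r=-1$ satisfies, for every $\mu$,
\[
|W(0)|_\mu+[W]_{\mu+1/2}\le C[F]_{\mu-1/2}.
\]
We know that $[W]_{a+1/2}\le C|\phi|_a$. Apply the estimate with $\mu=a+1$ to $W$ times a cutoff in $r$, and then with $\mu=a+3/2$ and a smaller cutoff. It follows that $|W(0)|_{a+1}$ and $\si^{1/2}|W(0)|_{a+3/2}$ are at most $C|\phi|_a$ in the respective ranges.

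At $r=0$ we have $\phi=\sN G^-\phi+W(0)$. Put $\gamma^-=1/\lambda^{(1)}-\lambda^{(0)}/(\lambda^{(1)})^2$ there, so that $\Op(\gamma^-)\sN-1\in\fR^{-1}$. Applying $\Op(\gamma^-)$ and using $|G^-\phi|_{a+1}\le C|\phi|_a$ gives \eqref{ND1} and \eqref{ND2}.

Since $\vA$ is continuous across $S$, the symbol $\lambda^{(1)}$ is the same for both phases. Finally, $R^\pm$ is symmetric. So \eqref{ND2} for $a=-1/2$ implies the case $a=-2$ by duality, and the intermediate cases by interpolation.
\end{proof}

Put $\gamma=\rho^+\gamma^++\rho^-\gamma^-$ and
\[
m=m^{(1)}+m^{(0)}=1/\gamma^{(-1)}-\gamma^{(-2)}/(\gamma^{(-1)})^2\in\Sigma^1.
\]
Thus $m^{(1)}=\lambda^{(1)}/\bar\rho$ is a smooth function of $\vA|_S$, and $m^{(0)}$ is affine in $\na\vA|_S$, with coefficients of the same kind.

\begin{proposition}\label{M}
Let $a=s_0-3/2$, or let $a=-1/2$ and $\varpi\equiv1$. Then
\begin{equation}\label{M1}
|\cM\psi-\Op(m)\psi|_{a+1}\le C|\psi|^*_{a+1,\si},\qquad|\cM G^\pm\phi-\phi/\bar\rho|_{a+1}\le C|\phi|_a.
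\end{equation}
In particular, $|\cM\psi|_{a+1}\le C|\psi|_{a+2}$.
\end{proposition}
\begin{proof}
Put $R'=1-\Op(m)(\rho^+G^++\rho^-G^-)$. By Proposition \ref{ND} and Lemma \ref{calc}, $R'$ gains one derivative in the range of \eqref{ND1}, and $\si^{1/2}R'$ gains $3/2$ derivatives in the range of \eqref{ND2}. Moreover,
\[
\cM\psi=\Op(m)\Pi\psi+R'\cM\psi.
\]
Take $f,\psi$ smooth and $\mu$ in the range of \eqref{ND1}. By \eqref{interp},
\[
|R'\cM\psi|_\mu\le C\ep|\cM\psi|_\mu+C_\ep\|\cM\psi\|_{H^{-1/2}}.
\]
Hence $|\cM\psi|_\mu\le C|\psi|_{\mu+1}$. If $\varpi\equiv1$, the case $\mu=0$ gives $\mu=-1$ by duality.

Now write $\psi=\psi_1+\si^{1/2}\psi_2$, and use $\mu=a$ for $\psi_1$ and $\mu=a-1/2$ for $\psi_2$. We get
\[
|R'\cM\psi|_{a+1}\le C(|\psi_1|_{a+1}+|\psi_2|_{a+1/2}),
\]
which proves the first estimate. The second follows from the first with $\psi=G^\pm\phi$, from \eqref{ND1}, and from the fact that $\Op(m)\Op(\gamma^\pm)-1/\bar\rho$ has order $-1$.
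\end{proof}

The area of $\Gamma_f$ is $\int_SL(y,f,\na f)\,dy$, where $L(y,r,\eta)$ is the Euclidean length of the covector $dr-\eta$. Its first variation gives
\begin{equation}\label{H}
H(f)=\dv_y\big(L_\eta(y,f,\na f)\big)-L_r(y,f,\na f).
\end{equation}
Put $l=L_{\eta\eta}(y,f,\na f)(\xi,\xi)$. This is a positive elliptic symbol in $\Sigma^2$, with no subprincipal part. With $b$ as in \eqref{b}, define
\[
w=\frac{\rho^+\vu^{+\top}+\rho^-\vu^{-\top}}{\bar\rho},\qquad \sW=\Op(iw\cdot\xi),
\]
\begin{equation}\label{P}
\cP(\bar f,\bar\theta)=\Pi\Big(2\sW\bar\theta+\sW^2\bar f+\Op(b)\bar f+\si\Op(m)\Op(l)\bar f\Big).
\end{equation}

\begin{proposition}\label{para}
We have $\cF(U)=-\cP(f,\theta)+\mathfrak g(U)$ with $|\mathfrak g(U)|_{s_0-1/2}\le C$. In particular, $|\cF(U)|^*_{s_0-3/2,\si}\le C$.
\end{proposition}
\begin{proof}
Apply \eqref{bony} to $L_\eta$ and $L_r$ in a chart in which $dy$ is Lebesgue measure. Since $H^{s_0}(S)\subset C^{3/2}$,
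\[
H(f)=\dv(T_{L_{\eta\eta}}\na f)+\dv(T_{L_{\eta r}}f)-T_{L_{\eta r}}\cdot\na f-T_{L_{rr}}f+R,
\]
with $\si|R|_{s_0+1/2}\le C\si(1+|f|_{s_0+1})^2\le C$. The three middle terms add up to an operator of order zero applied to $f$. By Lemma \ref{calc}(3), the first term is $-\Op(l)f$ modulo an operator in $\fR^1$ applied to $f$. Hence
\[
\si|H(f)+\Op(l)f|_{s_0+1/2}\le C,\qquad|\si H(f)|^*_{s_0-1/2,\si}\le C.
\]
By Proposition \ref{M} and \eqref{qg}, up to terms bounded in $|\cdot|_{s_0-1/2}$,
\[
\cF(U)=-\si\Op(m)\Op(l)f-\bar\rho^{-1}\sum_\pm\rho^\pm g^\pm.
\]
In \eqref{g}, the last term and the coefficients of $\na\theta$ and $\na_S^2f$ are bounded in $|\cdot|_{s_0-1/2}$. So \eqref{mult1} with $a=s_0-3/2$ replaces each product by its paradifferential version, with an error of the same kind. The resulting symbol acting on $f$ is
\[
\bar\rho^{-1}\sum_\pm\big((\vh^{\pm\top}\cdot\xi)^2-\rho^\pm(\vu^{\pm\top}\cdot\xi)^2\big)=-(w\cdot\xi)^2+b.
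\]
Lemma \ref{calc}(2) and $\Pi\cF=\cF$ conclude the proof.
\end{proof}

\subsection{The linearized system of $(f,\theta)$}
We now consider \eqref{P} for general time dependent real coefficients, with no relation among them. We assume:
\begin{itemize}
\item[(H1)] $m^{(1)},l,w\cdot\xi,b$ are bounded in the Lipschitz symbol classes, $m^{(0)}$ is bounded in $\Gamma^0(L^\infty)$, and $m^{(1)},l$ are positive and uniformly elliptic;
\item[(H2)] $m,l$ are bounded in $\Sigma^1,\Sigma^2$; the symbols $\pa_tm^{(1)},\pa_tl$ are bounded with coefficients in $L^\infty$, $\pa_tm^{(0)}$ with coefficients in $L^2$, and $\pa_tw,\pa_tb$ with coefficients in $L^\infty+\si^{1/2}L^4$.
\end{itemize}
By Lemma \ref{fields} and the trace theorem, these hold along every $(A,A')$-path. Note that $\pa_t\na\vA\in H^{s_0-2}$ has a trace in $L^2(S)$.

\begin{proposition}\label{lin}
Assume \textup{(H1)} and \textup{(H2)}. Let either $\si>0$ and $\tau=\si$, or $b\ge c_0|\xi|^2$ and $\tau=1$. For every $a\in\bR$, the Cauchy problem for
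\begin{equation}\label{linsys}
\pa_t\bar f=\bar\theta,\qquad\pa_t\bar\theta+\cP(\bar f,\bar\theta)=F
\end{equation}
is uniquely solvable in the norm $\cE=|\bar f|_{a+1,\si}+|\bar\theta|_a$, and
\[
\cE(t)\le C_0e^{C_1t/\tau}\Big(\cE(0)+\int_0^t|F|_a\,dt'\Big).
\]
The constant $C_0$ does not depend on the bounds in \textup{(H2)}.
\end{proposition}
\begin{proof}
By Lemma \ref{transfer} applied to the propagator, it suffices to treat $\varpi\equiv1$. We first consider solutions that are smooth in $y$. Removing $\Pi$ from \eqref{P} changes $F$ by a constant function of size $C\cE$, so we ignore $\Pi$. Put
\[
e=ml,\qquad\beta=l^{1/2}(m^{(1)}l)^{(a-1)/3}\in\Sigma^a,
\]
\[
\sB=\Op(\beta),\qquad\sK=\Op(b)+\si\Op(e).
\]
Since $2\{\beta,m^{(1)}l\}+\beta\{m^{(1)},l\}=0$, Lemma \ref{calc}(3) gives
\[
\sB\Op(m)\Op(l)-\Op(e)\sB\in\fR^{a+2}.
\]
Applied to $\si\bar f$, this operator contributes at most $C\si^{1/2}|\bar f|_{a+3/2}\le C\cE$ in $L^2$.

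Let $D=\pa_t+\sW$, $\Phi=\sB\bar f$ and $\Theta=\sB\bar\theta+\sW\Phi$. Then
\begin{align*}
D\Phi&=\Theta+(\pa_t\sB)\bar f,\\
D\Theta&=\sB\pa_t\bar\theta+2\sW\sB\bar\theta+\sW^2\sB\bar f+(\pa_t\sB)\bar\theta+\sW(\pa_t\sB)\bar f+(\pa_t\sW)\Phi.
\end{align*}
The operator $\pa_t\sB$ has order $a$. By Lemma \ref{calc}(1), $\pa_t\sW$ is the sum of an operator of order $1$ and $\si^{1/2}$ times an operator of order $3/2$, so $|(\pa_t\sW)\Phi|_0\le C|\Phi|_{1,\si}$. Commuting $\sB$ with $\sW$ and $\Op(b)$ gains one derivative. Using \eqref{linsys}, we obtain
\[
|D\Phi-\Theta|_{1,\si}+|D\Theta+\sK\Phi-\sB F|_0\le C\cE.
\]

The operator $\sW$ is antisymmetric and $\sK$ is symmetric. Lemma \ref{calc}(1),(2) show that $\sK$ and $[D,\sK]=\pa_t\sK+[\sW,\sK]$ define bounded forms for the norm $|\cdot|_{1,\si}$. Indeed, $\Op(\pa_tb)$ is the sum of an operator of order $2$ and $\si^{1/2}$ times one of order $5/2$, while $\Op(\pa_te)$ and $[\sW,\Op(e)]$ have order $3$. Therefore
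\begin{align*}
\frac d{dt}\big(|\Theta|_0^2+\langle\sK\Phi,\Phi\rangle\big)
&=2\operatorname{Re}\langle D\Theta,\Theta\rangle+2\operatorname{Re}\langle\sK\Phi,D\Phi\rangle+\langle[D,\sK]\Phi,\Phi\rangle\\
&\le C_1\cE^2+C_0\cE|F|_a.
\end{align*}
The derivative of $|\bar f|_a^2+|\bar\theta|_{a-2}^2$ obeys the same bound.

Suppose $b\ge c_0|\xi|^2$. By G\aa rding's inequality and the ellipticity of $\beta$, the energy
\[
|\Theta|_0^2+\langle\sK\Phi,\Phi\rangle+C_*(|\bar f|_a^2+|\bar\theta|_{a-2}^2)
\]
is equivalent to $\cE^2$ for large $C_*$, with constants depending only on (H1).

In the other case, $\langle\sK\Phi,\Phi\rangle\ge c\si|\Phi|_{3/2}^2-C|\Phi|_1^2$. Let $\mathsf J$ be the spectral projector of $(1-\Delta_S)^{1/2}$ onto $[0,R/\si]$. Then
\[
|\Phi|_1^2\le C|\mathsf J\Phi|_1^2+C(\si/R)|\Phi|_{3/2}^2.
\]
So for large $R$ the equivalence is restored by adding $C_*|\mathsf J\Phi|_1^2$ to the energy. The derivative of this term is at most $C\si^{-1}|\Phi|_1|\pa_t\Phi|_0\le C\si^{-1}\cE^2$. In both cases Gronwall's inequality gives the estimate.

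The formal adjoint of the second order equation for $\bar f$ has the same form, with $\Op(m)$ and $\Op(l)$ interchanged, up to the term $2\pa_t\sW$ and smoothing operators. The same proof applies to it, with $\beta=(m^{(1)})^{1/2}(m^{(1)}l)^{(a-1/2)/3}$. Since both estimates hold for every $a$, existence follows by the usual duality argument. Uniqueness follows from the estimate with $a-3$ in place of $a$, for which the computation above is justified.
\end{proof}

\subsection{The linearized system of $\alpha$}
\begin{proposition}\label{transport}
Let $V$ be tangent to $\pa\Om_*^\pm$ and let \eqref{VZ} hold. Let $Y$ solve $\pa_tY+\cL_VY=Z$ with $Y(0)=\alpha_0$. Then $\bar\alpha=\bP Y$ satisfies $\pa_t\bar\alpha=\bP(Z-\iota_Vd\bar\alpha)$, and
\[
\|\bar\alpha(t)\|_{s_0}\le C_0e^{Ct}(\|\alpha_0\|_{s_0}+Ct),
\]
with $C_0$ independent of $V$ and $Z$.
\end{proposition}
\begin{proof}
The form $dY=d\bar\alpha$ solves the same transport equation with source $dZ$. For each of the two equations, extend $V$, the source and the data beyond $\Om_*^\pm$. Since $V$ is tangent to the boundary, this does not affect the solution inside. By \eqref{prod},
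\[
\|\cL_VX-T_V\cdot\na X\|_{s_0-1}\le C\|V\|_{s_0}\|X\|_{s_0-1}.
\]
Since $V$ is Lipschitz, the flow of $\pa_t+T_V\cdot\na$ is bounded by $e^{Ct}$ on every $H^\mu$. By Lemma \ref{transfer} and Duhamel's formula, $\|Y\|_{s_0-1}+\|dY\|_{s_0-1}$ obeys the stated bound.

By Hodge theory \cite{Sch}, $\bP Y=\mathcal B\,dY+\mathcal HY$. Here $\mathcal B:H^\mu\to H^{\mu+1}$ is bounded for all $\mu\ge0$, and $\mathcal H$ is the projector onto the finite dimensional space of smooth harmonic fields. Hence $\|\bP Y\|_{s_0}\le C(\|dY\|_{s_0-1}+\|Y\|_{L^2})$.
\end{proof}

\section{Construction of the iteration map and stability}
\subsection{The iteration map}
\begin{proposition}\label{exist}
Let $\|U_0\|_{s_0,\si}\le A_0$, $\|f_0\|_{H^{5/2}}\le M_0+1$ and $|f_0|\le1-\frac32c_0$. Let either $\si>0$ and $\tau=\si$, or $\Lambda\ge\frac32c_0$ and $\tau=1$. There are $A$ and $c>0$, independent of $\si$ and depending on $\varpi$ only through $K$, such that \eqref{red} has a solution on $[0,c\tau]$ with $\|U\|_{s_0,\si}\le A$ and $|f|\le1-c_0$. In the second case $\Lambda\ge c_0$.
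\end{proposition}
\begin{proof}
Fix $s_1\in(5/2,s_0)$. Let $\mathcal X$ be the set of $(A,A')$-paths on $[0,T]$ with $U(0)=U_0$. It is nonempty and convex. By the Arzel\`a--Ascoli theorem it is compact in $C([0,T];X_0^{s_1})$.

By \eqref{path} and interpolation, $\|U(t)-U_0\|_{X_0^{s_1}}\le C(A,A')T^\eta$ for some $\eta>0$. By Lemma \ref{fields}, $\tilde\vz(t)-\tilde\vz(0)$ obeys a similar bound in $L^\infty$. So for small $T$ every path in $\mathcal X$ satisfies $|f|\le1-c_0$ and $\|f\|_{H^{5/2}}\le M_0+2$, and $\Lambda\ge c_0$ in the second case. The bounds in (H1) are controlled by $\|U\|_{X_0^{s_1}}$, and hence by $A_0$ alone.

Given $U\in\mathcal X$, let $(\bar f,\bar\theta)$ solve \eqref{linsys} with the coefficients of $U$ and $F=\mathfrak g(U)$. Let $\bar\alpha$ be given by Proposition \ref{transport}. The data are $U_0$ in both cases, and $\bar\theta$ keeps mean zero. By Propositions \ref{para}, \ref{lin} and \ref{transport}, $\bar U=(\bar f,\bar\theta,\bar\alpha)$ satisfies
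\[
\|\bar U(t)\|_{s_0,\si}\le C_0e^{C_1t/\tau}(A_0+C_1t),\qquad C_0=C_0(A_0)\ge1,\quad C_1=C_1(A,A').
\]
Choose $A=2C_0(A_0+1)$. If $\|\bar U\|_{s_0,\si}\le A$, the equations bound the left side of \eqref{path} for $\bar U$ by a constant depending only on $A$. Take this constant as $A'$. Finally take $T=c\tau$ with $c$ small. Then $U\mapsto\bar U$ maps $\mathcal X$ into itself.

This map is continuous. If $U_n\to U$ in $\mathcal X$, then $\vA_n\to\vA$ in $C^1$. By the variational estimate and interpolation, the fields converge in $H^{s_1}$, and $G_n^\pm$, $\cM_n$ converge in operator norm between $H^{-1/2}$ and $H^{1/2}$. Hence the coefficients converge uniformly and the sources converge as distributions. Every limit point of $\bar U_n$ therefore solves the linear problems for $U$, and so equals $\bar U$.

Schauder's theorem gives a fixed point, which solves \eqref{red}.
\end{proof}

\subsection{Stability}
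Here $\varpi\equiv1$, and we write $u^D=u_1-u_2$ for any quantity $u$.

\begin{proposition}\label{stab}
For $i=1,2$, let $U_i$ solve \eqref{red} on $[0,T]$ with coefficient $\si_i$, and let $\|U_i\|_{X_{\si_i}^{s_0}}\le A$. Let $\si=\si_2\le\si_1$. Assume either $\si>0$ and $\tau=\si$, or $\Lambda(U_2)\ge c_0$ and $\tau=1$. Then $\cD=\|U^D\|_{X^1_\si}$ satisfies
\[
\sup_{[0,T]}\cD\le Ce^{CT/\tau}\Big(\cD(0)+(\si_1-\si_2)\sup_{[0,T]}\big(1+\|f_1\|_{H^{7/2}}\big)\Big).
\]
\end{proposition}
\begin{proof}
\emph{Elliptic differences.} We have $\|\vA^D\|_1+\si^{1/2}\|\vA^D\|_{3/2}\le C\cD$. Apply Lemma \ref{neumann} with $a=1$ to the differences of \eqref{recover} and of \eqref{q}. The forcing terms $F$ are $\vA_1\alpha^D+\vA^D\zeta_2$ and $\vA^D\na q_2$, and the interior source for $q^D$ is at most $C\cD$ in $L^2$. Thus
\[
\|\tilde\vz^D\|_1+\|V^D\|_1+|[\rho q]^D|_{3/2}\le C\cD.
\]
Next let $|\phi|^*_{s_0-3/2,\si}\le C$, and let $v_i$ be the function defining $G_i^\pm\phi$. Then $\na v_2$ is bounded in $H^{s_0-1}+\si^{1/2}H^{s_0-3/2}$. In three dimensions, both $H^1\cdot H^{s_0-1}$ and $H^{3/2}\cdot H^{s_0-3/2}$ are contained in $H^1$. So $\|\vA^D\na v_2\|_1\le C\cD$, and
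\begin{equation}\label{GD}
|(G_1^\pm-G_2^\pm)\phi|_{3/2}\le C\cD.
\end{equation}

\emph{The interior.} The form $\omega=d\alpha$ satisfies
\[
\pa_t\omega^D+\cL_{V_1}\omega^D=dZ^D-\cL_{V^D}\omega_2.
\]
The right side is at most $C\cD$ in $L^2$, because $\omega_2,\na\tilde\vz_i\in L^\infty$, $\na\omega_2\in L^3$ and $H^1\subset L^6$. Also $\|\pa_t\alpha^D\|_0\le C\cD$. The $L^2$ energy estimate and the Hodge inequality give
\begin{equation}\label{aD}
\|\alpha^D(t)\|_1\le C\cD(0)+C\int_0^t\cD\,dt'.
\end{equation}

\emph{The interface.} Subtracting the identities $\sum\rho^\pm G^\pm(\pa_t\theta+g^\pm)=\Pi(\si H-[\rho q])$ for the two solutions, we find
\[
\pa_t\theta^D=\cM_1(\si H^D+\psi)-\sum_\pm\rho^\pm\cM_1G_1^\pm(g^\pm)^D+(\si_1-\si_2)\cM_1H(f_1),
\]
where
\[
\psi=-[\rho q]^D-\sum_\pm\rho^\pm(G_1^\pm-G_2^\pm)(\pa_t\theta_2+g_2^\pm).
\]
By \eqref{GD} and Proposition \ref{para}, $|\psi|_{3/2}\le C\cD$.

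Use a bar for the average over $\kappa\in[0,1]$ of a quantity evaluated at $f_2+\kappa f^D$. By \eqref{H},
\[
H^D=\dv(\bar L_{\eta\eta}\na f^D)+(\dv\bar L_{\eta r}-\bar L_{rr})f^D.
\]
Here $\si^{1/2}|\bar L_{\eta\eta}|_{s_0}\le C$ and $\si^{1/2}|\dv\bar L_{\eta r}-\bar L_{rr}|_{s_0-1}\le C$. So \eqref{mult2} with $a=1$ and Lemma \ref{calc}(3) yield
\[
\si|H^D+\Op(\bar l)f^D|_{3/2}+|\si H^D|^*_{1/2,\si}\le C\si^{1/2}|f^D|_2\le C\cD.
\]
The functions $\na\theta_1,\na^2f_1\in H^{s_0-3/2}$ are multipliers of $H^{1/2}(S)$. Hence $|g^D|_{-1/2}\le C\cD$ and
\[
\big|g^D-2\vu_2^\top\cdot\na\theta^D-\na_S^2f^D(\vz_2^\top,\vz_2'^\top)\big|_{1/2}\le C\cD.
\]
Now apply Proposition \ref{M} and \eqref{mult1}, both with $a=-1/2$. We obtain
\begin{equation}\label{thD}
\pa_t\theta^D+\cP(f^D,\theta^D)=(\si_1-\si_2)\cM_1H(f_1)+F,\qquad|F|_{1/2}\le C\cD.
\end{equation}
Here $\cP$ is formed with $\si$, the symbol $m$ of $f_1$, the symbol $\bar l$, and the coefficients $w,b$ of $U_2$. These satisfy (H1) and (H2) with the parameter $\si$.

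Finally, $|\cM_1H(f_1)|_{1/2}\le C(1+|f_1|_{7/2})$. Proposition \ref{lin} with $a=1/2$, together with \eqref{aD} and Gronwall's inequality, concludes the proof.
\end{proof}

\section{Continuous dependence and zero surface tension limit}
\begin{proof}[Proof of Theorem \ref{thm1} and Theorem \ref{thm2}\textup{(1)}]
Consider a convergent sequence $(\si_n,U_0^n)$ as in the statements, together with its limit. A constant sequence is allowed. The data are bounded in $X^{s_0}_{\si_n}$ in terms of $M_0$, and the pairs $(U_0^n,\si_n^{1/2}f_0^n)$ form a compact subset of $X_0^s\times H^{s+1}$.

The Littlewood--Paley tails of a compact set are uniformly small. So there is a nondecreasing sequence $\nu_j\to\infty$, with $\nu_0=1$ and $\nu_{j+1}\le2\nu_j$, such that the norms $\|U_0^n\|_{s,\si_n}$ with the weight $\nu$ are bounded. Take
\[
\varpi_j=\frac{1+\ep2^{j(s-s_0)}\nu_j}{1+\ep},\qquad K=s-s_0+1.
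\]
For small $\ep$ we have $\|U_0^n\|_{s_0,\si_n}\le A_0$ with the weight $\varpi$, where $A_0$ depends only on $s,s_0,c_0,M_0$. Propositions \ref{exist} and \ref{equiv} give solutions on $[0,c\tau]$ satisfying item 2 of Theorem \ref{thm1}. The constant $c$ does not depend on $\ep$ or $\nu$.

Uniqueness follows from Proposition \ref{stab}. To compare with a given second solution, we adapt $c_0$ and $\delta$ to it.

By Lemma \ref{fields}, $U^n$, $\si_n^{1/2}f^n$ and $\tilde\vz^n$ are bounded in $X_0^s$, $H^{s+1}$ and $H^s$ \emph{with the additional weight} $\nu$, uniformly in $n$ and $t$. They therefore lie in fixed compact subsets of the unweighted spaces. On such sets, convergence in a weaker norm implies convergence in the strong one. Since the solutions are continuous in time in a weaker norm, item 1 of Theorem \ref{thm1} follows.

In Proposition \ref{stab} we have $\|f_1\|_{H^{7/2}}\le C\si_1^{-1/2}$, so the last term there is at most $C(\si_1-\si_2)^{1/2}$. Hence $U^n\to U$ in $C([0,T];X_0^1)$, and the fields converge in $C([0,T];H^1)$. By the same compactness, they converge in the strong norms.
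\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}\textup{(2)}]
Take $s_0=s$. The quantity to be estimated is equivalent to $\sup_t\|U^\si-U^0\|_{X_0^1}$. If $s\ge3$, then $f^\si$ is bounded in $H^{7/2}$, and Proposition \ref{stab} gives the bound $C\si$.

Let $s<3$. We may assume that $\si$ is small. Mollify $U_0$ at frequency $\kappa=\si^{-1/2}$, using an extension operator for $\alpha$, and apply $\Pi$ and $\bP$. The resulting $U_{0,\kappa}$ is bounded in $X_\si^s$ and satisfies
\[
\|U_{0,\kappa}-U_0\|_{X_\si^1}\le C\kappa^{1-s},\qquad\|U_{0,\kappa}\|_{X_\si^3}\le C\kappa^{3-s}.
\]
Apply Proposition \ref{exist} with $\varpi_j$ proportional to $1+\kappa^{s-3}2^{j(3-s)}$. It gives solutions $U_\kappa^\si$ and $U_\kappa^0$ on a uniform interval, bounded in $X^s_\si$ and $X^s_0$ respectively, with $\|f_\kappa^\si\|_{H^{7/2}}\le C\kappa^{3-s}$. Using Proposition \ref{stab} for the pairs $(U^\si,U^\si_\kappa)$, $(U^\si_\kappa,U^0_\kappa)$ and $(U^0_\kappa,U^0)$, we get
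\[
\|U^\si-U^0\|_{X_0^1}\le C(\kappa^{1-s}+\si\kappa^{3-s})\le C\si^{(s-1)/2}.
\]

Finally, suppose that the difference is $o(\si)$. Then \eqref{thD} with $\si_2=0$ gives $\pa_t\theta^D=\si\cM_{f^\si}H(f^\si)+o(\si)$ in $H^{-1/2}$. Integrate in time, divide by $\si$ and let $\si\to0$. We find $\int_0^t\cM_{f^0}H(f^0)\,dt'=0$ for all $t$. Hence $\Pi H(f_0)=0$.
\end{proof}

\section{Further discussion: sharpness}
\subsection{The regularity threshold}
\begin{proof}[Proof of Theorem \ref{thm3}\textup{(1)}]
Consider smooth solutions of \eqref{els} on $\bT^2\times(\bR/2\mathbb Z)$ that are symmetric under the reflection $x_3\mapsto-x_3$. Their third components vanish on $x_3=0$ and $x_3=\pm1$, so they solve \eqref{mhd}--\eqref{bc} with $f\equiv0$. By the classical theory, smooth symmetric data give such a solution for as long as its $H^3$ norm stays bounded. We define all fields near $(0,0,-1/2)$, which we take as the origin, and extend them by symmetry.

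Let $\vz_*$ be a smooth divergence free field supported in $|x|<1/4$ and equal to $(x_1,-x_2,0)$ near $0$. Put
\[
\bar\vz=\frac Ln\sum_{j=1}^n2^{-j}\vz_*(2^jx).
\]
The $j$-th summand is $O(2^{-j/2})$ in $H^2$ and $O(2^{j/2})$ in $H^3$. By almost orthogonality, $\|\bar\vz\|_{H^{5/2}}\le CL/\sqrt n$. Given $\eta,L>0$, fix $n$ with $L/\sqrt n\le\eta$. On a small ball $B$ about the origin, $\bar\vz=L(x_1,-x_2,0)$.

For large $\kappa$ let
\[
\psi=\eta\kappa^{-s-1}e^{-Lt}\phi(e^{-Lt}x_1,e^{Lt}x_2,x_3)\sin(\kappa e^{Lt}x_2),\qquad\bar\vz'=(0,\pa_3\psi,-\pa_2\psi).
\]
Here $\phi$ is smooth, $\|\phi\|_{L^2}=1$, and its support is so small that $\psi$ is supported in $B$ for $t\le\ep$. As $\kappa\to\infty$, $\|\bar\vz'(t)\|_{H^s}$ tends to an absolute constant times $\eta e^{sLt}$. A direct computation gives
\[
\pa_t\bar\vz+\bar\vz'\cdot\na\bar\vz=\pa_t\bar\vz'+\bar\vz\cdot\na\bar\vz'=-L\pa_3\psi\,\mathbf e_2.
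\]
The right side is $O(\kappa^{j-s-1})$ in $H^j$, and $\|\na^j\bar\vz'\|_{L^\infty}=O(\kappa^{j-s})$.

Let $(\vz,\vz')=(\bar\vz+\vv,\bar\vz'+\vv')$ be the exact solution with the same data, and put
\[
N=\sum_{j\le3}\kappa^{-j}\|\na^j(\vv,\vv')\|_{L^2}.
\]
Then $\|\na(\vv,\vv')\|_{L^\infty}\le C\kappa^{5/2}N$. In the standard $H^3$ energy estimate for $(\vv,\vv')$, the terms containing $\bar\vz$ contribute $CN$, and those containing $\bar\vz'$ contribute $C\kappa^{1-s}N$. Hence
\[
N'\le C(1+\kappa^{5/2}N)N+C\kappa^{-s-1},\qquad N(0)=0,
\]
with $C$ independent of $\kappa$. Since $s>3/2$, for large $\kappa$ the solution exists on $[0,\ep]$ and $N\le C\kappa^{-s-1}$. Thus $\|(\vv,\vv')\|_{H^s}\le C/\kappa$.

For large $\kappa$ we conclude that $E_s(0)\le C'\eta$ and $E_s(\ep)\ge c'\eta e^{sL\ep}$, where $C',c'$ do not depend on $\eta$ or $L$. Choose $\eta=\ep/C'$, and then $L$ large.
\end{proof}

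\subsection{The lifespan}
\begin{proof}[Proof of Theorem \ref{thm3}\textup{(2)}]
Let $U_*$ be the planar sheet, with constant coefficients $w_*,b_*$. Its symbols are $m=|\xi|/\bar\rho$ and $l=|\xi|^2$. Since $b_*$ is negative on an open cone, for small $\si$ there is a frequency $k$ of the torus with $|k|\sim\si^{-1}$ and
\[
\kappa^2:=-b_*(k)-\si|k|^3/\bar\rho\sim\si^{-2}.
\]
Keep $f_0=0$ and $\alpha_0=\alpha_*$, and take $\theta_0=\eta|k|^{1/2-s}\cos(k\cdot y)$, where $\eta$ is a small multiple of $\ep$.

Suppose that, for some sequence $\si\to0$, there are solutions with $E_s\le A$ on $[0,L\si]$. We use Sections 3 and 4 with $s_0=s$ and $\varpi\equiv1$. By \eqref{path} and interpolation, $U\to U_*$ in $X_0^{s_1}$ for $s_1<s$, uniformly on $[0,L\si]$. Hence the principal symbols in \eqref{P} converge in the $L^\infty$ symbol norms to those of $U_*$.

Take the $k$-th Fourier coefficient of $\pa_t\theta+\cP(f,\theta)=\mathfrak g(U)$. Replacing $\cP$ by its constant coefficient limit produces an error $o(|k|^{3/2-s})$, because $\theta\in H^{s-1/2}$, $f\in H^{s+1/2}$ and $\si|k|\sim1$. The coefficient of $\mathfrak g(U)$ is $O(|k|^{1/2-s})$. Therefore $F=|k|^{s+1/2}e^{itw_*\cdot k}\hat f(t,k)$ satisfies
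\[
F''-\kappa^2F=o(\si^{-2}),\qquad F(0)=0,\qquad|F'(0)|\sim\eta/\si.
\]
It follows that $|F(L\si)|\ge c\eta\sinh(cL)-o(1)$, with $c>0$ independent of $L$. For large $L$ this contradicts $|F|\le CA$.
\end{proof}

\appendix
\section{Paradifferential operators}
\subsection{Products and compositions}
Let $T_u$ be Bony's paraproduct in dimension $n$. If $a\le a_1$, $a<a_1+a_2-n/2$ and $a_1+a_2>0$, then
\begin{equation}\label{prod}
\|T_uv\|_a\le C\|u\|_{L^\infty}\|v\|_a,\qquad\|uv-T_uv\|_a\le C\|u\|_{a_1}\|v\|_{a_2}.
\end{equation}
If also $a\le a_2$, then $\|uv\|_a\le C\|u\|_{a_1}\|v\|_{a_2}$. The usual proofs \cite[Section 2.8]{BCD} apply with weights. In a paraproduct the weight falls on the factor of higher frequency, and in the remainder one uses that $\varpi$ is nondecreasing.

For $a>0$ and smooth $F$ with compact support in $x$,
\begin{align}
\|F(x,u)\|_a&\le C(\|u\|_{L^\infty})(1+\|u\|_a),\label{moser}\\
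\|F(x,u)-T_{\pa_uF}u\|_{a+3/2}&\le C(\|u\|_{L^\infty})(1+\|u\|_{C^{3/2}})(1+\|u\|_a).\label{bony}
\end{align}
To see this, treat a cutoff of $x$ as a further component of $u$. The telescoping proof in \cite[Section 2.8]{BCD} writes each left side as a linear operator applied to $u$. That operator has the stated bound on every $H^\mu$ with $\mu>0$, so Lemma \ref{transfer} applies.

\subsection{Symbolic calculus on $S$}
For a function space $E$, let $\Gamma^k(E)$ consist of the symbols on $T^*S\setminus0$, homogeneous of degree $k$, whose $\xi$-derivatives in charts are bounded in $E$ for $|\xi|=1$. An operator has \emph{order $k$} if it is bounded from $H^\mu$ to $H^{\mu-k}$ for all $\mu$. Each such bound below involves finitely many seminorms of the symbols.

We write $p\in\Sigma^k$ if $p=p^{(k)}+p^{(k-1)}$ and
\[
p^{(k)},\quad\si^{1/2}p^{(k)},\quad p^{(k-1)},\quad\si^{1/2}p^{(k-1)}
\]
are bounded, uniformly in $\si$, in $\Gamma^k(W^{1,\infty})$, $\Gamma^k(C^{3/2})$, $\Gamma^{k-1}(L^\infty)$ and $\Gamma^{k-1}(C^{1/2})$ respectively. We write $R\in\fR^k$ if $R$ has order $k$ and $\si^{1/2}R$ has order $k-1/2$, uniformly in $\si$.

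Choose finitely many charts in which $dy$ is Lebesgue measure, and subordinate cutoffs with $\sum\chi_i^2=1$. With the Euclidean paradifferential operators $T_p$ of \cite{Met}, put
\[
\Op(p)=\tfrac12\sum_i\chi_i(T_p+T_{\bar p}^*)\chi_i,\qquad\{p,p'\}=\pa_\xi p\cdot\pa_yp'-\pa_yp\cdot\pa_\xi p'.
\]

\begin{lemma}\label{calc}
\textup{(1)} We have $\Op(p)^*=\Op(\bar p)$, and $\Op(p)$ preserves real functions if $\bar p(y,\xi)=p(y,-\xi)$. If $p\in\Gamma^k(L^q)$ with $2\le q\le\infty$, then $\Op(p)$ has order $k+2/q$.

\textup{(2)} For Lipschitz symbols of degrees $k,k'$, the operator $\Op(p)\Op(p')-\Op(pp')$ has order $k+k'-1$. If $p\ge c|\xi|^k$ and $k>0$, then
\[
\langle\Op(p)u,u\rangle\ge c'\|u\|_{H^{k/2}}^2-C\|u\|_{L^2}^2.
\]

\textup{(3)} Let $p\in\Sigma^k$ and $p'\in\Sigma^{k'}$. In any chart in which $dy$ is Lebesgue measure, $\Op(p)$ agrees, between smooth cutoffs and modulo $\fR^{k-1}$, with $T_{\tilde p}$, where $\tilde p=p+\frac1{2i}\pa_y\cdot\pa_\xi p^{(k)}$. Moreover,
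\[
\Op(p)\Op(p')-\Op\big(pp'+\tfrac1{2i}\{p^{(k)},p'^{(k')}\}\big)\in\fR^{k+k'-1}.
\]

\textup{(4)} For $-2\le a\le s_0-3/2$,
\begin{align}
|uv-\Op(u)v|_{a+1}&\le C|u|_{s_0-1/2}|v|_a,\label{mult1}\\
|uv-\Op(u)v|_{a+3/2}&\le C|u|_{s_0}|v|_a.\label{mult2}
\end{align}
\end{lemma}
\begin{proof}
Expand a symbol in Fourier series in the angle of $\xi$. The coefficients decay rapidly in $E$, while the operator bounds below grow polynomially in the index. So it suffices to treat $T_uP$, with $u\in E$ and $P$ a classical pseudodifferential operator with smooth symbol. Part (1) then follows from Bernstein's inequality.

Let $\varrho\in\{1/2,1,3/2\}$, where $C^1$ stands for $W^{1,\infty}$. We use three facts.
\begin{itemize}
\item[(a)] The operators $T_uT_v-T_{uv}$ and $T_u^*-T_{\bar u}$ have order $-\varrho$. Their norms are bounded by $C(\|u\|_{L^\infty}\|v\|_{C^\varrho}+\|u\|_{C^\varrho}\|v\|_{L^\infty})$ and $C\|u\|_{C^\varrho}$.
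\item[(b)] If $P$ has order $k$, then $[P,T_u]$ has order $k-\varrho$ for $\varrho\le1$. For $\varrho=3/2$ the same holds after subtracting $\frac1i\sum_jT_{\pa_ju}P^{(j)}$, where $P^{(j)}$ is obtained by differentiating the symbol in $\xi_j$. The norms are bounded by $C\|u\|_{C^\varrho}$.
\item[(c)] For a smooth change of variables $\kappa$, the operator $\kappa^*T_u\kappa_*-T_{u\circ\kappa}$, between cutoffs, has order $-\varrho$ and norm at most $C\|u\|_{C^\varrho}$.
\end{itemize}
Facts (a) and (b) are the standard Euclidean calculus \cite{Met}. Fact (c) is a case of Alinhac's theorem \cite{Al}, and can be seen directly. If $v$ has frequency $2^j$, both operators map it to frequencies comparable to $2^j$, up to rapidly decaying tails. Both images differ from $(u\circ\kappa)v$ by $O(2^{-j\varrho}\|u\|_{C^\varrho}\|v\|_{L^2})$ in $L^2$.

Let $p=u(y)p_0(y,\xi)$ with $p_0$ smooth. Let $P$ have principal symbol $p_0$ and zero subprincipal symbol; this is invariant under changes of chart preserving $dy$ \cite[Theorem 18.1.33]{Hor}. By (a) and (b), each of $\frac12(T_p+T_{\bar p}^*)$ and $T_{\tilde p}$ equals $\frac12(T_uP+PT_u)$ modulo order $k-3/2$. By (c), the latter operator does not depend on the chart, to the same accuracy. The cutoffs in $\Op$ produce no subprincipal term, since $\sum\chi_i\na\chi_i=0$.

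The composition formulas now follow in a single chart from (a) and (b). With $\varrho=1$ the remainder has order $k+k'-1$, and only Lipschitz norms of principal symbols and $L^\infty$ norms of subprincipal symbols occur. In the expansion to order $k+k'-3/2$, each remainder contains at most \emph{one} further factor, namely a $C^{3/2}$ norm of a principal symbol or a $C^{1/2}$ norm of a subprincipal one. This factor is $O(\si^{-1/2})$, which proves (2) and (3). G\aa rding's inequality follows by comparing $\Op(p)$ with $\Op(\sqrt p)^2$.

Finally, (4) follows from \eqref{prod} with $n=2$, from (a), and from the embeddings $H^{s_0-1/2}(S)\subset W^{1,\infty}$ and $H^{s_0}(S)\subset C^{3/2}$.
\end{proof}

\end{document}
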